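\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem*}{Problem}

\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cI{\mathcal I}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{A note on the Steger--Wormald algorithm\\ for random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Steger--Wormald algorithm builds a $d$-regular graph on $n$ vertices one edge at a time. It joins two non-adjacent vertices with probability proportional to the product of the numbers of edges they still lack, and it stops when no edge can be added. Its output was known to be asymptotically uniform for $d\le n^{1/2-\epsilon}$. We prove that for every $d=o(n)$ the output is within total variation distance $o(1)$ of a uniformly random $d$-regular graph. This gives a sampler with expected running time $O(nd)$ in the whole of this range. The range is sharp for a single run: if $d/n$ is a small positive constant, the algorithm gets stuck with probability bounded away from zero.
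\end{abstract}

\section{Introduction}

We study the random greedy algorithm of Steger and Wormald~\cite{SW} for generating regular graphs. Let $1\le d<n$ with $nd$ even, and let $G(0)$ be the empty graph on $[n]$. Given $G(i)$, write $r_v=d-\deg_{G(i)}(v)$. A vertex $v$ is {\em active} if $r_v>0$, and a pair of distinct, non-adjacent, active vertices is {\em available}. To form $G(i+1)$ we add an available pair $uv$, chosen with probability proportional to $r_ur_v$. The algorithm stops at the first graph $G(M)$ with no available pair, and it {\em fails} if $G(M)$ is not $d$-regular. Our aim is to compare $G(M)$ with the uniformly random $d$-regular graph $G_{n,d}$ on $[n]$.

The algorithm grew out of the pairing model~\cite{Bol}, in which each vertex receives $d$ points and the points are matched at random. That model gives $G_{n,d}$ when it produces no loop or multiple edge, but this is very unlikely unless $d$ is small. Steger and Wormald choose the pairs one by one, and discard only the offending pair when a loop or multiple edge would appear. Their algorithm is fast and widely used. The difficulty is to show that the discarded pairs do not bias its output.

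Steger and Wormald proved that all $d$-regular graphs are produced with asymptotically the same probability for $d$ up to about $n^{1/28}$. Kim and Vu~\cite{KV} extended this to $d\le n^{1/3-\epsilon}$, and they used the algorithm in their work on sandwiching random regular graphs~\cite{KV2}. Bayati, Kim and Saberi~\cite{BKS} proved asymptotic uniformity in total variation for $d\le n^{1/2-\epsilon}$. As far as we know, this is the largest range established so far; see the survey~\cite{Gre}. The exact samplers of Gao and Wormald~\cite{GW} and of Arman, Gao and Wormald~\cite{AGW} also require $d=o(\sqrt n)$, the latter having expected running time $O(nd+d^4)$. Markov chain methods~\cite{CDG,JS} give approximate samplers for all $d$ in polynomial time.

A greedy algorithm of this kind can be badly biased. If the weights $r_ur_v$ are replaced by equal weights, we get the random $d$-process, and Harangi and M\'arton~\cite{HM} recently showed that its output is asymptotically singular to $G_{n,d}$ for every fixed $d\ge31$. For the weights $r_ur_v$, the work cited above leaves the following question.

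\begin{problem*}
For which $d=d(n)$ does the Steger--Wormald algorithm produce an asymptotically uniform $d$-regular graph? In particular, does it do so beyond $d=\sqrt n$?
\end{problem*}

We show that it does so for all $d=o(n)$.

\begin{theorem}\label{thm:main}
There are absolute constants $C,p_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] For all $1\le d<n$ with $nd$ even,
\[ d_{\rm TV}\big(G(M),G_{n,d}\big)\le C\,(d/n)^{1/120}. \]
\item[(ii)] For every $\delta>0$ there is $c>0$ such that, if $n$ is large and $\delta n\le d\le p_0n$, the algorithm fails with probability at least $c$.
\end{enumerate}
\end{theorem}

\noindent
Thus, among degrees $d\le p_0n$, a single run is asymptotically uniform if and only if $d=o(n)$. In that case the proof also gives an implementation with expected running time $O(nd)$, the order of the size of the output. The exponent $1/120$ has not been optimized. Part~(i) concerns total variation, so unlike~\cite{KV} it does not estimate the probability of every individual graph. We also do not determine whether the output conditioned on success is asymptotically uniform for linear $d$.

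Our starting point is the critical interval method that Bohman, Frieze and Lubetzky~\cite{BFL} used for random greedy triangle-packing. It exploits the drift of a variable back toward its trajectory to prove error bounds that shrink with time. Earlier self-correcting estimates appear in~\cite{BP,TWZ}, and Hofstad~\cite{Hof} applied critical intervals to the $d$-process. Here the method lets us follow the algorithm until a bounded number of edges are missing. We then compare the algorithm, step by step, with a process that reveals the edges of $G_{n,d}$. Comparisons with a uniformly random order of these edges are familiar from~\cite{DFRS,GIM}. We pass $\sqrt n$ by using a biased order that nevertheless gives no information about the unrevealed edges.

\section{The algorithm in detail}

We first introduce the variables to be tracked. Put
\[ p=d/n,\qquad R=R(i)=nd-2i,\qquad \rho=R/n. \]
Then $R=\sum_vr_v$, and $\rho$ is the average of the $r_v$. We use $R$ as a clock that runs down to zero. Writing $N(v)$ for the neighborhood of $v$ in $G(i)$, define
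\[ X_v=r_v-\rho,\qquad Y_v=\sum_{w\in N(v)}X_w,\qquad V=\sum_{v\in[n]}X_v^2. \]
The variable $Y_v$ matters because it determines the total weight of the neighbors of $v$, to which $v$ cannot be joined again:
\begin{equation}\label{eq:S}
S_v:=\sum_{w\in N(v)}r_w=(d-r_v)\rho+Y_v.
\end{equation}
One expects $X_v$ to have order $\sqrt\rho$ when $\rho$ is large, and so $V$ to have order $R$. We use the error function
\[ f=R^{1/10}\big(1+\sqrt\rho\,\big). \]
All of these quantities are defined for any graph on $[n]$ with maximum degree at most $d$. We call such a graph {\em typical} if
\begin{align}
|X_v|&\le f &&\text{for all active }v,\label{eq:X}\\
|Y_v|&\le R^{2/3} &&\text{for all active }v,\label{eq:Y}\\
V&\le 3R.\label{eq:V}
\end{align}
The constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ are absolute throughout.

\begin{theorem}\label{thm:track}
There are absolute constants $p_0,L_0>0$ with the following property. Let $d\le p_0n$, and let $L$ be even with $L_0\le L\le nd$. With probability $1-O(1/L)$, the algorithm reaches the step $i_0$ at which $R=L$, and $G(i)$ is typical for every $i\le i_0$.
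\end{theorem}

All three bounds decrease as the algorithm runs, and we need this. For example, a step will contribute about $\max_v(Y_v/R)^4$ to a relative entropy, so we need $|Y_v|$ to be well below $R^{3/4}$ even when $R$ is bounded.

Our second ingredient describes the unrevealed part of $G_{n,d}$. An {\em instance} is a pair $I=(r,H)$, where $r$ is a vector of $n$ non-negative integers with even sum and $H$ is a graph on $[n]$. Active vertices, available pairs and the sums $S_v=\sum_{w\in N_H(v)}r_w$ are defined as before. A {\em completion} of $I$ is a graph with degree sequence $r$ that shares no edge with $H$. Let $P(uv)=P_I(uv)$ be the probability that a uniformly random completion contains $uv$. For a function $c$ on the active vertices, let $\osc c=\max c-\min c$.

\begin{theorem}\label{thm:edge}
There is an absolute constant $\varepsilon\in(0,1/100)$ with the following property. Let $(r,H)$ be an instance with $R=\sum_vr_v>0$, let $\Delta\ge\max\{4,\max_vr_v\}$, and suppose that
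\begin{equation}\label{eq:sparse}
S_u+2\Delta^2\le\varepsilon R\qquad\text{for all active }u.
\end{equation}
Then a completion exists, and there are numbers $c_u\in[0.99,1.01]$ such that every available pair $uv$ satisfies $0<P(uv)\le 2r_ur_v/R$ and
\begin{equation}\label{eq:edge}
\frac{r_ur_v}{R\,P(uv)}=c_uc_v+\frac{r_ur_v}{R}+O\Big(\frac\Delta R\Big).
\end{equation}
Moreover, with $m_u=\big(S_u+\sum_vP(uv)r_v\big)/R$, we have
\begin{equation}\label{eq:osc}
\osc c=O\big(\osc m+\Delta/R\big).
\end{equation}
\end{theorem}

\noindent
Direct switching arguments, as in~\cite{GO,McK}, estimate $P(uv)$ with a relative error that in our setting has order $d/n$. We need an error of order $1/n$ for most of the process.

We end this section with an informal account of how the two theorems combine. If the edges of $G_{n,d}$ are revealed in uniformly random order, the next edge is $uv$ with probability proportional to $P(uv)$. This differs from the rule of the algorithm by a relative error of order $(|X_u|+|X_v|)/n$, which is about $\sqrt d/n$. The squares of these errors add up to about $d^2/n$, so that comparison stops at $d=\sqrt n$. Suppose instead that we reveal a remaining edge $uv$ with probability proportional to $a_u+a_v$, for some vertex weights $a$. The normalizing constant is $\sum_wr_wa_w$ whatever the remaining edges are, so those edges stay uniformly distributed. We can therefore remove any error that is a sum of a function of $u$ and a function of $v$. By~\eqref{eq:edge}, what is left has order $1/n$ in root mean square for most of the process, and its squares add up to $O(d/n)$.

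\section{Proof of Theorem~\ref{thm:track}}\label{sec:track}

The proof follows the scheme of~\cite{BFL}. We show that each variable, when it is close to its bound, drifts toward zero faster than the bound does. To break the bound it must cross a critical interval against this drift. We bound the probability of a crossing that begins at a given step, and then sum over the steps. A crossing that begins at clock value $R$ involves one of at most $R$ active vertices, which keeps the sum small even when $L$ does not grow with $n$.

Set
\[ \Delta=\rho+f,\qquad \kappa=p+R^{-1/12}. \]
We choose $p_0$ small and $L_0$ large, so that $\kappa$ is below any absolute constant we need. Since $\rho^2\le pR$, we have
\begin{equation}\label{eq:sizes}
1+\rho\le\Delta\le2(\rho+R^{1/5}),\qquad \Delta^2=O(\kappa R),\qquad f\le2R^{7/20}.
\end{equation}
Let $T$ be the first step $i\le i_0$ at which $G(i)$ is not typical, with $T=\infty$ if there is none. In the following calculations $G(i)$ is typical and $R\ge L$. Expectations are conditional on $G(i)$, and $Z^+$ denotes the value of a variable $Z$ at step $i+1$.

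We have $r_v\le\Delta$ for all $v$, and $S_v\le pR+R^{2/3}$ for active $v$. As $\sum_wX_w=0$, we also have
\begin{equation}\label{eq:CS}
\sum_wr_wX_w=V,\qquad \sum_wr_w|X_w|\le(\Delta R)^{1/2}V^{1/2}\le R\sqrt{3\Delta},
\end{equation}
by Cauchy--Schwarz. For active $w$, the total weight of the vertices that form an available pair with $w$ is, by~\eqref{eq:S},
\[ D_w=R-r_w-S_w=(1-p)R+(\rho-1)r_w-Y_w\ge R/2. \]
Hence the total weight of the available pairs is
\[ Q=\tfrac12\sum_wr_wD_w\ge R^2/4. \]
In particular, the algorithm does not stop at this step. Let $\bar D=2Q/R$ and $\bar Y$ be the averages of $D_w$ and $Y_w$ with weights $r_w/R$. By~\eqref{eq:CS},
\[ D_w-\bar D=(\rho-1)(X_w-V/R)-(Y_w-\bar Y). \]
So the next edge contains the active vertex $w$ with probability
\begin{equation}\label{eq:hit}
\frac{r_wD_w}{Q}=\frac{2r_w}{R}(1+\sigma_w),\qquad\text{where}\quad\sigma_w=\tau X_w+O(R^{-1/3}).
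\end{equation}
Here $\tau=(\rho-1)/\bar D$ does not depend on $w$, and $|\tau|\le2\Delta/R$. The probability in~\eqref{eq:hit} is at most $4\Delta/R$. For inactive $w$ we read $r_w\sigma_w$ as $0$.

We start with $X_v$, for an active vertex $v$. Since $\rho$ drops by $2\rho/R$ in one step,
\begin{equation}\label{eq:driftX}
\E[X_v^+-X_v]=-\frac2R(X_v+r_v\sigma_v)=-\frac2R\big(X_v+O(\kappa f)\big).
\end{equation}
For the second equality we used $|r_v\tau|=O(\kappa)$ and, from~\eqref{eq:sizes} and $\rho\le\sqrt R$,
\[ \Delta R^{-1/3}\le2(1+\sqrt\rho\,)=2R^{-1/10}f. \]
The one-step change is $O(1)$, and its variance is at most $4\Delta/R$.

Next consider $Y_v$, again with $v$ active. We will twice use
\begin{equation}\label{eq:nbr}
\sum_{w\in N(v)}r_wX_w=\rho Y_v+\sum_{w\in N(v)}X_w^2=O(\Delta R^{2/3}+R).
\end{equation}
The change in $Y_v$ has two parts. The first comes from the present neighbors of $v$. It is $O(1)$, and its mean is
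\[ -\frac2R\Big(Y_v+\sum_{w\in N(v)}r_w\sigma_w\Big). \]
By~\eqref{eq:hit} and~\eqref{eq:nbr}, the sum here is
\[ O\Big(\frac\Delta R(\Delta R^{2/3}+R)+R^{-1/3}S_v\Big)=O(\kappa R^{2/3}). \]
The second part arises when an edge $vw$ is added, and it equals $X_w-1+2/n$. By~\eqref{eq:CS} and~\eqref{eq:nbr}, its mean is
\[ \frac{r_v}{Q}\Big(V-r_vX_v-\sum_{w\in N(v)}r_wX_w+O(R)\Big)
=O\Big(\frac{\Delta}{R^2}(\Delta R^{2/3}+R)\Big)=O(\kappa R^{-1/3}). \]
Altogether,
\begin{equation}\label{eq:driftY}
\E[Y_v^+-Y_v]=-\frac2R\big(Y_v+O(\kappa R^{2/3})\big).
\end{equation}
The one-step change is $O(f)$. Its variance is $O(1+f^2\Delta/R)=O(R^{1/5})$, because $f^2\le2R^{1/5}\Delta$.

Finally, we have $V=\sum_wr_w^2-R^2/n$, so adding $uv$ changes $V$ by $-2(X_u+X_v)+2-4/n$, which is $O(f)$. From~\eqref{eq:CS} and~\eqref{eq:hit},
\[ \sum_wr_wX_w\sigma_w=O\big(\Delta^2V/R+R^{2/3}\sqrt\Delta\,\big)=O(\kappa R). \]
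It follows that
\begin{equation}\label{eq:driftV}
\E[V^+-V]\le2-\frac4R\sum_wr_wX_w(1+\sigma_w)=2-\frac{4V}{R}+O(\kappa).
\end{equation}

Now let $Z$ be one of $\pm X_v$, $\pm Y_v$, $V$, and let $h$ be the corresponding bound $f$, $R^{2/3}$ or $3R$. The critical interval for $Z$ is
\[ [\,0.9h,\ h\,]. \]
Suppose that $Z$ lies in this interval. In the first two cases $h$ drops in one step by at most $(2/3+O(1/R))\,2h/R$, while by~\eqref{eq:driftX} and~\eqref{eq:driftY} the expected drop in $Z$ is at least $(0.9-O(\kappa))\,2h/R$. In the third case $h$ drops by $6$, while by~\eqref{eq:driftV} the expected drop in $Z$ is at least $8.8-O(\kappa)$. In each case $Z-h$ has negative drift.

For a step $j$, let $T_j$ be the first $i\ge j$ such that $i\ge\min\{T,i_0\}$, or $Z$ is outside its critical interval, or the vertex associated with $Z$ (if any) is inactive. Then $Z-h$, started at $j$ and stopped at $T_j$, is a supermartingale.

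Suppose that $Z$ breaks its bound at step $T\le i_0$. Let $j$ be least such that $Z(i)\ge0.9h(i)$ for all $j\le i\le T$. As $Z(0)=0$, we have $j\ge1$. The one-step changes of $Z$ and $h$ before $T$ are $O(R^{-1/10}h)$, so $Z(j)\le0.95h(j)$. The associated vertex is active at $T$, and hence at all earlier steps. Thus $T_j=T$, and the supermartingale started at $j$ rises by at least $a=h(j)/20$.

We use Freedman's inequality~\cite{Fre} in the following form. If a martingale has increments bounded in absolute value by $B$, and its conditional variances sum to at most $W$, then it rises by $a$ or more with probability at most $\exp(-a^2/(2W+2aB))$. We apply this, conditionally on the history up to step $j$, to the martingale part of our supermartingale. With all quantities evaluated at step $j$, the estimates above give
\[
\begin{array}{c|c|c|c}
Z&B&W&a^2/(W+aB)\\ \hline
\pm X_v&O(1)&O(\Delta)&\Omega(R^{1/10})\\
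\pm Y_v&O(R^{7/20})&O(R^{6/5})&\Omega(R^{2/15})\\
V&O(R^{7/20})&O(R^{17/10})&\Omega(R^{3/10})
\end{array}
\]
In the first row we summed $\Delta/R=n^{-1}+R^{-9/10}+n^{-1/2}R^{-2/5}$ over the remaining steps, and used $f^2/\Delta\ge\frac12\min\{f^2/\rho,f\}\ge\frac12R^{1/10}$.

At most $R(j)$ vertices are active at step $j$, so at most $4R(j)+1$ variables can begin a crossing there. We conclude that
\[ \P(T\le i_0)\le\sum_{R\ge L}(4R+1)\exp\big(-\Omega(R^{1/10})\big)=O(1/L), \]
as required. \qed

\section{Proof of Theorem~\ref{thm:edge}}

We first obtain a crude bound by switchings. We then show that conditioning on one pair has very little effect on the other edge probabilities. For this we derive a recursion and show that it is a contraction, an idea that comes from the enumeration method of Liebenau and Wormald~\cite{LW}. The product form in~\eqref{eq:edge} then follows by switching around $4$-cycles.

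Call the given instance $I_0$. In this section $R$ and $\Delta$ always keep their values for $I_0$. Put $\eta=\Delta/R$ and $K=\lfloor\varepsilon/\eta\rfloor$. By~\eqref{eq:sparse} we have $\eta\le\varepsilon$ and $K\ge\lfloor2\Delta\rfloor\ge8$. For an instance $I=(r,H)$ and any pair $z$ of vertices, we define two {\em operations}:
\[ I+z=(r,\,H\cup\{z\}),\qquad I/z=(r-\mathbf 1_z,\,H\cup\{z\}). \]
The second is allowed when both vertices of $z$ are active. If $z\notin H$, these operations correspond to conditioning a random completion to avoid $z$, and to conditioning it to contain $z$ and then removing $z$. Let $\cI_k$ be the set of instances obtained from $I_0$ by at most $k$ operations.

Give each vertex $v$ of an instance $r_v$ {\em points}. A {\em pairing} is a perfect matching of the points whose projection to the vertices is a completion. Each completion comes from exactly $\prod_vr_v!$ pairings. For an available pair $uv$, a given point of $u$ and a given point of $v$ are therefore matched in a uniform pairing with probability
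\[ q_I(uv)=P_I(uv)/(r_ur_v). \]
We put $q_I=0$ on all other pairs, so that $\sum_vr_vq_I(uv)=1$ for active $u$.

Let $I=(r,H)\in\cI_K$, and let $F$ be a graph with maximum degree at most $\Delta$. A point is {\em blocked} for $u$ if it lies in $u$ or in a neighbor of $u$ in $H\cup F$. An operation removes at most two points and increases $S_u$ by at most $\Delta$. So~\eqref{eq:sparse} shows that $I$ has at least $(1-2\varepsilon)R$ points, and that at most $2\varepsilon R$ of them are blocked for any one active vertex.

\begin{lemma}\label{lem:crude}
Every $I\in\cI_K$ has a completion, and $q_I\le2/R$. In particular, $P_I\le\varepsilon$.
\end{lemma}

\begin{proof}
Take a largest matching of points that projects to a simple graph $F$ sharing no edge with $H$. Suppose that it misses two points $\alpha,\beta$, lying in vertices $a,b$, which may be equal. By maximality every unmatched point is blocked for $a$. So there are at least $(1-4\varepsilon)R$ ordered matched pairs $(\gamma,\omega)$, and in one of them $\gamma$ is not blocked for $a$ and $\omega$ is not blocked for $b$. Replace $\gamma\omega$ by $\alpha\gamma$ and $\beta\omega$. The two new edges are distinct: $\gamma$ and $\omega$ lie in different vertices, and $\gamma$ is not in $b$, whose points are blocked for $a$. We have found a larger matching, a contradiction.

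Now fix points $\alpha\in a$ and $\beta\in b$, with $ab$ available. In a pairing that contains $\alpha\beta$, at least $(1-6\varepsilon)R\ge R/2$ ordered matched pairs $(\gamma,\omega)$ have $\gamma$ not blocked for $a$ and $\omega$ not blocked for $b$. For each of these, the switching
\begin{equation}\label{eq:switch}
\alpha\beta,\ \gamma\omega\ \longmapsto\ \alpha\gamma,\ \beta\omega
\end{equation}
gives a pairing, from which the original pairing and $(\gamma,\omega)$ can be recovered. Hence $q_I(ab)\le2/R$, and $P_I(ab)\le2\Delta^2/R\le\varepsilon$.
\end{proof}

For $k\le K-1$, let $\delta_k$ be the maximum of $R\,|q_I(e)-q_J(e)|$ over all $I\in\cI_k$, all $J$ obtained from $I$ by one operation, and all pairs $e$ available in $J$. The sequence $\delta_k$ is non-decreasing, and $\delta_k\le2$. If the operation acts on the pair $z$, then
\begin{equation}\label{eq:Pstable}
|P_I(e)-P_J(e)|\le\varepsilon\delta_k+2\eta\qquad\text{for every pair }e\ne z.
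\end{equation}
Indeed, both probabilities vanish if $e\in H$. Otherwise write $P(e)=r_ur_vq(e)$, where $e=uv$. The product $r_ur_v$ changes by at most $\Delta$, and if it remains positive then $q(e)$ changes by at most $\delta_k/R$.

\begin{lemma}\label{lem:stable}
If $\varepsilon$ is a sufficiently small absolute constant, then $\delta_2=O(\eta)$. Also $q_{I_0}(e)=(1+O(\varepsilon))/R$ for every available $e$, with an implicit constant independent of $\varepsilon$.
\end{lemma}

\begin{proof}
Up to and including~\eqref{eq:contract}, implicit constants do not depend on $\varepsilon$. Let $I=(r,H)\in\cI_{K-3}$, let $ab$ and $ac$ be distinct available pairs, and fix points $\alpha,\beta,\gamma$ in $a,b,c$. Take a uniform pairing conditioned to contain $\alpha\beta$, and let $F$ be its projection. Let $g_I(a,b,c)$ be the probability that $ac\notin F$ and the partner $\omega$ of $\gamma$ is not blocked for $b$.

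On this event the vertex $w$ containing $\omega$ is none of $a,b,c$, and~\eqref{eq:switch} replaces the edges $ab,cw$ by two new edges $ac,bw$. In the resulting pairing $ab$ is absent, and the partner of $\beta$ is not blocked for $c$. The same switching with $b$ and $c$ interchanged is the inverse map. Therefore
\begin{equation}\label{eq:balance}
q_I(ab)\,g_I(a,b,c)=q_I(ac)\,g_I(a,c,b).
\end{equation}

To compute $g_I$, put $I_1=I/ab$ and $I_2=I_1+ac$. Condition first on $ac\notin F$, and then on $w$. Let $U$ be any set of at most five vertices that contains $a,b,c$. By Lemma~\ref{lem:crude}, the event $w\in U$ has probability $O(\eta)$. Hence
\begin{equation}\label{eq:g}
g_I(a,b,c)=\big(1-P_{I_1}(ac)\big)\Big(1-\sum_{w\notin U}r_w\,q_{I_2}(cw)\,\theta_I(w)\Big)+O(\eta),
\end{equation}
where the sum is restricted to $w$ with $cw$ available in $I_2$, and
\[ \theta_I(w)=\begin{cases}1&\text{if }bw\in H,\\ P_{I_2/cw}(bw)&\text{otherwise.}\end{cases} \]
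By Lemma~\ref{lem:crude} and the bound on blocked points,
\begin{equation}\label{eq:theta}
\sum_{w\notin U}r_w\theta_I(w)\le3\varepsilon R.
\end{equation}
It follows that $g_I=1-O(\varepsilon)$. Combining~\eqref{eq:balance} with $\sum_cr_cq_I(ac)=1$, we find that $q_I(ab)>0$ and
\begin{equation}\label{eq:rec}
\frac1{q_I(ab)}=r_b+\sum_{\substack{c\ne b\\ ac\text{ available}}}r_c\,\frac{g_I(a,b,c)}{g_I(a,c,b)}.
\end{equation}
The right side is $(1+O(\varepsilon))R$, which proves the second assertion.

Now let $I\in\cI_k$ with $k\le K-4$, and let $J$ be obtained from $I$ by an operation on $z$. Let $ab$ and $ac$ be distinct pairs available in $J$, so that neither is $z$. We compare~\eqref{eq:g} for $I$ and $J$, taking $U=\{a,b,c\}\cup z$. For $w\notin U$, the value $r_w$, the availability of $cw$ and the condition $bw\in H$ are the same in both formulas. The instances $J_1$, $J_2$ and $J_2/cw$ arise from $I_1$, $I_2$ and $I_2/cw$ by the operation on $z$, and the latter three belong to $\cI_{k+3}$. By the definition of $\delta_{k+3}$ and by~\eqref{eq:Pstable},
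\begin{align*}
|q_{I_2}(cw)-q_{J_2}(cw)|&\le\delta_{k+3}/R,\\
|P_{I_1}(ac)-P_{J_1}(ac)|&\le\varepsilon\delta_{k+3}+2\eta,\\
|\theta_I(w)-\theta_J(w)|&\le\varepsilon\delta_{k+3}+2\eta.
\end{align*}
Using~\eqref{eq:theta} and $q\le2/R$, we see that the two sums in~\eqref{eq:g} differ by at most $5\varepsilon\delta_{k+3}+4\eta$. Thus
\[ |g_I(a,b,c)-g_J(a,b,c)|=O(\varepsilon\delta_{k+3}+\eta). \]
Next compare~\eqref{eq:rec} for $I$ and $J$. The term $r_b$ and the terms with $c\in z$ contribute $O(\Delta)$. The other terms have the same indices $c$ and the same coefficients $r_c$. Consequently
\[ \big|1/q_I(ab)-1/q_J(ab)\big|=O\big(R(\varepsilon\delta_{k+3}+\eta)\big). \]
Multiplying by $R\,q_I(ab)q_J(ab)\le4/R$ gives
\begin{equation}\label{eq:contract}
\delta_k\le C_1(\varepsilon\delta_{k+3}+\eta)\qquad(k\le K-4)
\end{equation}
for an absolute constant $C_1$. Take $\varepsilon\le1/(2C_1)$ and iterate, using $\delta_{K-1}\le2$. We obtain $\delta_2=O(\eta+2^{-K/3})$. Since $2^{-K/3}=O(1/K)=O(\eta/\varepsilon)$, this is $O(\eta)$ once $\varepsilon$ is fixed.
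\end{proof}

From now on $r,H,P,q$ refer to $I_0$. For an available pair $uv$, put
\[ \phi(uv)=\log\frac{1-P(uv)}{R\,q(uv)}. \]
By the two lemmas, we may choose $\varepsilon$ so that $|\phi|\le1/200$.

Let $a,b,c,w$ be distinct vertices such that $ab,cw,ac,bw$ are available. The probability that a uniform completion contains $ab,cw$ and avoids $ac,bw$ is
\[ P(ab)\,P_{I_0/ab}(cw)\,\big(1-P_{I_0/ab/cw}(ac)\big)\big(1-P_{(I_0/ab/cw)+ac}(bw)\big). \]
By Lemma~\ref{lem:stable} and~\eqref{eq:Pstable}, this equals
\[ (1+O(\eta))\,r_ar_br_cr_w\,q(ab)\,q(cw)\big(1-P(ac)\big)\big(1-P(bw)\big). \]
Exactly as many completions contain $ac,bw$ and avoid $ab,cw$, as we see by exchanging these edges. Equating the two probabilities gives
\begin{equation}\label{eq:four}
\phi(ab)+\phi(cw)=\phi(ac)+\phi(bw)+O(\eta).
\end{equation}

In the graph of available pairs, any three active vertices have a common neighbor, by~\eqref{eq:sparse}. For a triangle $uab$ in this graph, set
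\[ \psi(u;a,b)=\tfrac12\big(\phi(ua)+\phi(ub)-\phi(ab)\big). \]
By~\eqref{eq:four}, passing to a triangle that differs in just one of $a,b$ changes $\psi$ by $O(\eta)$. Any two triangles $uab$ and $ua'b'$ are linked by the sequence $uab$, $uaw$, $ua'w$, $ua'b'$, where $w$ is a common neighbor of $u,a,a'$. So $\psi(u;a,b)$ depends only on $u$, up to $O(\eta)$. Fix one triangle for each active $u$, and let $c_u=\exp\psi(u;a,b)\in[0.99,1.01]$. An available pair $uv$ lies in some triangle $uvw$, and $\phi(uv)=\psi(u;v,w)+\psi(v;u,w)$. Therefore
\begin{equation}\label{eq:product}
\frac{1-P(uv)}{R\,q(uv)}=(1+O(\eta))\,c_uc_v.
\end{equation}
As $P(uv)=r_ur_vq(uv)$, this is~\eqref{eq:edge}.

It remains to prove~\eqref{eq:osc}. Multiply~\eqref{eq:product} by $r_vq(uv)/c_v$, and sum over all $v$ for which $uv$ is available. This gives
\[ c_u=\frac1R\sum_v\frac{r_v}{c_v}-\sum_v\frac{\mu_u(v)}{c_v}+O(\eta),\qquad
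\mu_u(v)=\frac{(\mathbf 1_{uv\in H}+P(uv))\,r_v}{R}, \]
where the sums now run over all active $v$, and $P(uu)=0$. The first sum does not depend on $u$. Also $\sum_v\mu_u(v)=m_u\le(S_u+\Delta^2)/R\le\varepsilon$, so the second sum is within $2\varepsilon\osc c$ of $m_u/\min c$. Hence
\[ \osc c\le2\osc m+4\varepsilon\osc c+O(\eta), \]
and~\eqref{eq:osc} follows. \qed

\section{Proof of Theorem~\ref{thm:main}}

We return to the notation of Section~\ref{sec:track}. A graph $H$ with maximum degree at most $d$ defines the instance $(r,H)$ with $r_v=d-\deg_H(v)$. Decrease $p_0$ and increase $L_0$ if necessary. By~\eqref{eq:S} and~\eqref{eq:sizes}, Theorem~\ref{thm:edge} then applies, with $\Delta=\rho+f$, to every typical graph with $R\ge L_0$.

For part~(i) we may assume that $p$ is smaller than any given absolute constant, by taking $C$ large. Then $n\ge1/p$ is large as well. Set
\[ L=2\lceil p^{-1/20}\rceil. \]
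Call $H$ {\em trivial} if every $r_v\le1$ and no two active vertices are adjacent. Call $H$ {\em good} if either $R>L$ and $H$ is typical, or $R\le L$ and $H$ is trivial.

\begin{lemma}\label{lem:end}
With probability $1-O(1/L+L^2p^{1/9})$, the algorithm succeeds and visits only good graphs.
\end{lemma}

\begin{proof}
From a trivial graph the algorithm visits only trivial graphs and succeeds. By Theorem~\ref{thm:track}, it is enough to bound the probability that $T=\infty$ and $G(i_0)$ is not trivial.

Give each vertex $d$ points, and let each new edge use a uniformly random free point at each of its ends. Consider a typical graph with $L\le R\le n$. Here $\Delta=O(R^{1/10})$, so by~\eqref{eq:hit} a given free point is used in the next step with probability $2/R+O(R^{-4/3})$. Two given free points are both used with probability at most $1/Q\le4/R^2$. So both remain free with probability $1-4/R+O(R^{-4/3})$. Let $L\le R''\le R'\le n$ be even, and condition on any history up to clock value $R'$. Multiplying over the steps, we find that the probability that $T=\infty$ and two given free points are still free at $R''$ is
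\begin{equation}\label{eq:survive}
O\big((R''/R')^2\big).
\end{equation}

Let $R_2=2\lfloor n/2\rfloor$ and $R_1=2\lceil n^{1/3}\rceil$, so that $L\le R_1\le R_2$. A typical graph at $R_2$ has $\sum_vr_v^2=V+\rho R_2\le4n$. It thus has $O(n)$ pairs of free points lying in a common vertex. By~\eqref{eq:survive}, the probability that $T=\infty$ and one of these pairs is still free at $R_1$ is $O(n^{-1/3})$.

If none is, then all $r_v\le1$ from $R_1$ onward, and no later edge has an active end. A typical graph at $R_1$ has at most $R_1(pR_1+R_1^{2/3})$ edges between active vertices, by the bound on $S_v$. By~\eqref{eq:survive}, the probability that $T=\infty$ and one of these edges still has both ends active at $L$ is $O(L^2(p+n^{-1/9}))$. The lemma follows, since $1/n\le p$.
\end{proof}

For each graph $H$ with maximum degree at most $d$, we now choose positive weights $a_u=a_u(H)$ on the active vertices. If $H$ is typical and $R>L$, take the numbers $c_u$ from Theorem~\ref{thm:edge}, let $c_*=\min c$, and set
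\[ a_u=c_*c_u-\frac{c_*^2}{2}+\frac{\rho r_u-\rho^2/2}{R}\in[0.4,0.6]. \]
In all other cases set $a_u=1$.

Sample $G_{n,d}$, and reveal its edges one at a time by the following rule. If the revealed graph is $H$, choose the edge $uv$ of $G_{n,d}\setminus H$ with probability
\[ \frac{a_u+a_v}{A(H)},\qquad\text{where }A(H)=\sum_wr_wa_w. \]
These probabilities sum to $1$, because $G_{n,d}\setminus H$ has degree sequence $r$. The probability of revealing a given initial sequence of edges is thus the same for every $d$-regular graph that contains them. Hence, given the history, $G_{n,d}\setminus H$ is a uniform completion. The revealed graphs therefore form a Markov chain that ends at $G_{n,d}$. Its transition probabilities, and those of the algorithm, are
\[ \pi'_H(uv)=\frac{P(uv)(a_u+a_v)}{A(H)}\qquad\text{and}\qquad\pi_H(uv)=\frac{r_ur_v}{Q}, \]
respectively. Write $D(\cdot\,\|\,\cdot)$ for relative entropy.

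\begin{lemma}\label{lem:KL}
Let $H$ be good, with $R>0$. Then $\pi_H$ and $\pi'_H$ have the same support. They are equal if $R\le L$, and otherwise
\[ D(\pi_H\,\|\,\pi'_H)=O(n^{-2}+R^{-4/3}). \]
\end{lemma}

\begin{proof}
If $R\le L$, both are uniform on the pairs of active vertices. So let $R>L$. By Theorem~\ref{thm:edge}, both supports are the set of available pairs. From~\eqref{eq:S} and $\sum_vP(uv)=r_u$ we get
\[ m_u=p+\frac1R\Big(Y_u+\sum_vP(uv)X_v\Big). \]
The sum is $O(\Delta^{3/2})$, by $P(uv)\le2\Delta r_v/R$ and~\eqref{eq:CS}. So~\eqref{eq:Y} and~\eqref{eq:osc} give
\[ (\osc c)^2=O(R^{-2/3}+\Delta^3/R^2)=O(R^{-2/3}+\Delta/R). \]
Our choice of weights gives the identity
\[ c_uc_v+\frac{r_ur_v}R=a_u+a_v+(c_u-c_*)(c_v-c_*)+\frac{X_uX_v}R. \]
Substituting it in~\eqref{eq:edge}, we obtain
\[ \frac{r_ur_v}{R\,P(uv)(a_u+a_v)}=1+\xi_{uv},\qquad
\xi_{uv}=O\Big(\frac{|X_uX_v|}R+\frac\Delta R+R^{-2/3}\Big). \]
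In particular $|\xi|=O(\kappa)$, so $|\xi|\le1/2$. Thus $\pi'_H$ is proportional to $\pi_H/(1+\xi)$. Taking expectations under $\pi_H$, and using $\log x\le x-1$ twice,
\[ D(\pi_H\,\|\,\pi'_H)=\E\log(1+\xi)+\log\E\frac1{1+\xi}\le\E\frac{\xi^2}{1+\xi}\le2\,\E\,\xi^2. \]
By~\eqref{eq:V} and $Q\ge R^2/4$,
\[ \E\Big(\frac{X_uX_v}R\Big)^2\le\frac{\big(\sum_ur_uX_u^2\big)^2}{2QR^2}\le\frac{2\Delta^2V^2}{R^4}\le\frac{18\Delta^2}{R^2}. \]
The lemma follows, as $\Delta/R\le2/n+2R^{-4/5}$ by~\eqref{eq:sizes}.
\end{proof}

Consider a third chain, which starts at the empty graph and uses $\pi_H$ when $H$ is good and $\pi'_H$ otherwise. By Lemma~\ref{lem:KL} it makes only moves that the revealing chain can make, so it is well defined. By the chain rule, the relative entropy of its trajectory with respect to that of the revealing chain is at most
\[ \sum_{L<R\le nd}O(n^{-2}+R^{-4/3})=O(p+L^{-1/3}). \]
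The third chain can also be coupled with the algorithm so that the two agree until they reach a graph that is not good. Pinsker's inequality, $d_{\rm TV}\le\sqrt{D/2}$, and Lemma~\ref{lem:end} now give
\[ d_{\rm TV}\big(G(M),G_{n,d}\big)=O\big(p^{1/2}+L^{-1/6}+L^2p^{1/9}\big)=O(p^{1/120}). \]
This proves part~(i).

For the running time, implement each step by drawing uniform pairs of free points until their vertices form an available pair, and abort after $2nd$ draws in total. At a good graph a draw is accepted with probability $Q/\binom R2\ge1/2$, and only $nd/2$ acceptances are needed. By Lemma~\ref{lem:end} and the Chernoff bound, the estimate in~(i) holds for this implementation too. Keep the free points in an array and the edges in a hash table. Then each draw takes constant expected time, with unit cost for arithmetic and random choices on $O(\log n)$-bit integers. The total expected time is $O(nd)$.

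Finally we prove part~(ii). Fix an even constant $L=L(\delta)\ge L_0$ so large that $\delta L>2L^{2/3}$ and the event in Theorem~\ref{thm:track} has probability at least $1/2$. On this event, let $u$ be an active vertex of $H=G(i_0)$. For large $n$, \eqref{eq:S} and~\eqref{eq:Y} give
\[ S_u\ge\delta L-L^2/n-L^{2/3}>0, \]
so $u$ has an active neighbor $v$ in $H$. By Lemma~\ref{lem:crude}, the instance $(r,H)/uv$ has a completion. It has $L/2-1$ edges, and the algorithm adds exactly these edges next with probability at least $L^{-L}$. After that only $u$ and $v$ are active, and they are adjacent. So the algorithm fails with probability at least $\frac12L^{-L}$. \qed

\begin{thebibliography}{99}

\bibitem{AGW} A. Arman, P. Gao and N. Wormald, Fast uniform generation of random graphs with given degree sequences, {\em Random Structures Algorithms} 59 (2021).

\bibitem{BKS} M. Bayati, J.H. Kim and A. Saberi, A sequential algorithm for generating random graphs, {\em Algorithmica} 58 (2010).

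\bibitem{BFL} T. Bohman, A. Frieze and E. Lubetzky, A note on the random greedy triangle-packing algorithm, {\em J. Comb.} 1 (2010).

\bibitem{BP} T. Bohman and M. Picollelli, SIR epidemics on random graphs with a fixed degree sequence, {\em Random Structures Algorithms} 41 (2012).

\bibitem{Bol} B. Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, {\em European J. Combin.} 1 (1980).

\bibitem{CDG} C. Cooper, M. Dyer and C. Greenhill, Sampling regular graphs and a peer-to-peer network, {\em Combin. Probab. Comput.} 16 (2007).

\bibitem{DFRS} A. Dudek, A. Frieze, A. Ruci\'nski and M. \v{S}ileikis, Embedding the Erd\H{o}s--R\'enyi hypergraph into the random regular hypergraph and Hamiltonicity, {\em J. Combin. Theory Ser. B} 122 (2017).

\bibitem{Fre} D.A. Freedman, On tail probabilities for martingales, {\em Ann. Probab.} 3 (1975).

\bibitem{GIM} P. Gao, M. Isaev and B.D. McKay, Sandwiching dense random regular graphs between binomial random graphs, {\em Probab. Theory Related Fields} 184 (2022).

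\bibitem{GO} P. Gao and Y. Ohapkin, Subgraph probability of random graphs with specified degrees and applications to chromatic number and connectivity, {\em Random Structures Algorithms} 62 (2023).

\bibitem{GW} P. Gao and N. Wormald, Uniform generation of random regular graphs, {\em SIAM J. Comput.} 46 (2017).

\bibitem{Gre} C. Greenhill, Generating graphs randomly, arXiv:2201.04888.

\bibitem{HM} V. Harangi and K. M\'arton, An excess of cycles in the random $d$-process, arXiv:2612.10804.

\bibitem{Hof} J. Hofstad, Behavior of the minimum degree throughout the $d$-process, arXiv:2308.16111.

\bibitem{JS} M. Jerrum and A. Sinclair, Fast uniform generation of regular graphs, {\em Theoret. Comput. Sci.} 73 (1990).

\bibitem{KV} J.H. Kim and V.H. Vu, Generating random regular graphs, {\em Combinatorica} 26 (2006).

\bibitem{KV2} J.H. Kim and V.H. Vu, Sandwiching random graphs: universality between random graph models, {\em Adv. Math.} 188 (2004).

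\bibitem{LW} A. Liebenau and N. Wormald, Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph, {\em J. Eur. Math. Soc.} 26 (2024).

\bibitem{McK} B.D. McKay, Subgraphs of random graphs with specified degrees, {\em Congr. Numer.} 33 (1981).

\bibitem{SW} A. Steger and N.C. Wormald, Generating random regular graphs quickly, {\em Combin. Probab. Comput.} 8 (1999).

\bibitem{TWZ} A. Telcs, N. Wormald and S. Zhou, Hamiltonicity of random graphs produced by 2-processes, {\em Random Structures Algorithms} 31 (2007).

\end{thebibliography}

\end{document}
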